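\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Removable singularities for quasilinear equations]{Removable singularities for $C^1$ solutions of the $p$-Laplace and minimal surface equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

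\begin{abstract}
We study the equation $\dv DF(\nabla u)=0$ in $\R^{n+1}$, $n\ge1$, where either $F$ is $C^2$ with positive definite Hessian, or $F(\xi)=|\xi|^p/p$ with $1<p<\infty$. For nearly quadratic $F$ we compare, in $L^2(\nu)$, the gradient of the nonlinear potential of a measure $\nu$ with the Riesz transform of $\nu$. This has the following consequences for an arbitrary compact set $E$.
\begin{enumerate}
\item $E$ is removable for $C^1$ solutions if and only if it is removable for $C^1$ harmonic functions. Thus the removable sets do not depend on the equation, and they have a geometric description.
\item $E$ is removable for Lipschitz solutions with gradient close to a fixed non-degenerate slope if and only if its Lipschitz harmonic capacity vanishes.
\item A corner Cantor set with non-increasing densities $\theta_k$ is removable for $C^1$ solutions if and only if $\sum_k\theta_k^2=\infty$.
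\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine the compact sets that are removable for $C^1$ weak solutions of
\begin{equation}\label{eq}
\dv DF(\nabla u)=0
\end{equation}
in $\R^d$, $d=n+1\ge2$. The model cases are the minimal surface equation, where $F(\xi)=\sqrt{1+|\xi|^2}$, and the $p$-Laplace equation. A compact set $E$ is \emph{removable} for a class of solutions if, for every open set $\Omega$, each function of that class in $\Omega$ which solves \eqref{eq} in $\Omega\setminus E$ also solves it in $\Omega$. Restricting to $\Omega\supset E$ would not change our results. We call $F\in C^1(\R^d)$ \emph{elliptic at $\xi_0$} if it is $C^2$ near $\xi_0$ and $D^2F(\xi_0)$ is positive definite.

For a Radon measure $\mu$ put
\[
\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad
\beta_\mu(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\frac{\dist(y,L)^2}{r^2}\,d\mu(y),
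\]
where $L$ runs over all hyperplanes, and
\[
\theta^*(\mu)=\sup_{x,r}\theta_\mu(x,r),\qquad
J_\mu(x)=\int_0^\infty\beta_\mu(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r .
\]
A non-zero compactly supported $\mu$ is a \emph{Jones--Wolff measure} if $\theta^*(\mu)<\infty$ and $\int J_\mu\,d\mu<\infty$. It has \emph{zero density} if $\lim_{r\to0}\theta_\mu(x,r)=0$ for $\mu$-a.e.\ $x$.

For the Laplacian, removability in the Lipschitz and $C^1$ classes is measured by the capacities $\kappa$ and $\kappa_c$ of Paramonov \cite{Pa90}. Volberg \cite{Vo03} described $\kappa$, and Ruiz de Villa and Tolsa \cite{RT10} described $\kappa_c$, in terms of the Riesz transform
\[
\mathcal R\mu(x)=\int\frac{x-y}{|x-y|^{d}}\,d\mu(y).
\]
D\k{a}browski and Tolsa \cite{DT24}, complementing work of Girela-Sarri\'on \cite{Gi19}, made this description geometric. In particular, $\kappa(E)>0$ if and only if $E$ supports a Jones--Wolff measure. See \cite{To26} for a survey.

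For nonlinear equations, sharp results are available on both sides of these two classes. Let $0<\alpha<1$. Kilpel\"ainen and Zhong \cite{KZ02} showed that the removable sets for $C^{0,\alpha}$ $p$-harmonic functions are those of zero $\HH^{d-p+\alpha(p-1)}$ measure. Pokrovskii \cite{Pok05a} showed that the removable sets for $C^{1,\alpha}$ minimal graphs are those of zero $\HH^{n+\alpha}$ measure; see \cite{Pok05b} for the $p$-Laplacian.

In the class $C^1$ we are aware only of one-sided criteria. Sets of $\sigma$-finite $\HH^n$ measure are removable, and the divergence structure alone gives no more \cite{Pon13}. In the other direction, potential estimates \cite{KM13,DZ21} produce a $C^1$ solution with datum $\mu$ when $\int_0^r\theta_\mu(x,s)\,ds/s\to0$ uniformly. These estimates use no cancellation. Our main result closes the gap.

\begin{theorem}\label{thm1}
Let $F$ be elliptic at every point of $\R^d$, or let $F(\xi)=|\xi|^p/p$ with $1<p<\infty$. For a compact set $E\subset\R^d$, the following are equivalent:
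\begin{enumerate}
\item[(a)] $E$ is removable for $C^1$ solutions of \eqref{eq};
\item[(b)] $E$ is removable for $C^1$ harmonic functions;
\item[(c)] $E$ supports no Jones--Wolff measure with zero density.
\end{enumerate}
\end{theorem}

The equivalence of (b) and (c) already follows from \cite{RT10,DT24}. Both implications between (a) and (c) come from the next theorem, which also covers Lipschitz functions.

\begin{theorem}\label{thm2}
Let $F$ be elliptic at $\xi_0$. There is $\rho_0>0$ such that the following holds for every $0<\rho\le\rho_0$ and every compact $E\subset\R^d$.
\begin{enumerate}
\item Suppose that $u$ is locally Lipschitz in an open set $\Omega$, that $|\nabla u-\xi_0|\le\rho$, and that $u$ solves \eqref{eq} in $\Omega\setminus E$ but not in $\Omega$. Then $E$ supports a Jones--Wolff measure. If $u\in C^1(\Omega)$, it supports one with zero density.
\item Suppose that $E$ supports a Jones--Wolff measure. Then there is a Lipschitz function $u$ on $\R^d$ with $|\nabla u-\xi_0|\le\rho$ such that $-\dv DF(\nabla u)$ is a non-zero positive measure on $E$. If the given measure has zero density, we can take $u\in C^1(\R^d)$.
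\end{enumerate}
\end{theorem}

The key idea comes from Molero, Mourgoglou, Puliatti and Tolsa \cite{MMPT21}, who treat linear operators with Dini-type coefficients. They freeze the coefficients scale by scale. They then use the fact that the Riesz transform controls all smooth odd kernels to bound the error by a small multiple of the Riesz transform itself, and they absorb it.

We follow this plan for $F=\frac12|\xi|^2+\ve^2G$. If $-\dv DF(\nabla w)=\nu=-\Delta v$, we prove that
\begin{equation}\label{key}
\|\nabla w-\nabla v\|_{L^2(\nu)}^2\lesssim\ve^2\bigl(\|\mathcal R\nu\|_{L^2(\nu)}^2+\theta^*(\nu)^2\|\nu\|\bigr).
\end{equation}
Here there is no kernel, and the coefficients $D^2F(\nabla w)$ have no uniform modulus of continuity. The proof of \eqref{key} has three steps.
\begin{enumerate}
\item The control of odd kernels gives a square function estimate for the distance from $\nu$ to flat measures (Proposition \ref{pack}).
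\item At every scale we freeze $\nabla w$ to a field with two values, one on each side of a hyperplane. The error is linear in that distance (Lemma \ref{frozen}).
\item The stress--energy tensor replaces the antisymmetry of the Riesz kernel. It converts this error into a bound for the martingale differences of $\nabla w-\nabla v$ (Lemmas \ref{test} and \ref{ML1}).
\end{enumerate}

Two further tools of the linear theory need substitutes. We pass from distributions to positive measures by an obstacle problem, as in \cite{KZ02}. The passage from $L^2$ to $L^\infty$ is usually made by duality \cite{DO82}; we use instead a fixed point and an induction on scales (Lemma \ref{ML2}).

\begin{corollary}\label{cor1}
If $F$ is elliptic at some point, then every compact set that is removable for Lipschitz solutions of \eqref{eq} has $\kappa(E)=0$. Moreover, there is $\rho_0(d)>0$ such that $E$ is removable for minimal graphs with $|\nabla u|\le\rho_0$ if and only if $\kappa(E)=0$.
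\end{corollary}

We do not prove that $\kappa(E)=0$ implies removability for Lipschitz solutions whose gradient has large oscillation.

Let $2^{-d/n}\le\lambda_k\le\lambda_0<1/2$ for $k\ge1$. The \emph{corner Cantor set} is obtained from the unit cube by replacing, at step $k$, each cube with its $2^d$ corner cubes of ratio $\lambda_k$. Its densities are $\theta_k=2^{-kd}(\lambda_1\cdots\lambda_k)^{-n}$.

\begin{corollary}\label{cor2}
For $F$ as in Theorem \ref{thm1}, the corner Cantor set is removable for $C^1$ solutions if and only if $\sum_k\theta_k^2=\infty$.
\end{corollary}

The choice $\theta_k\approx k^{-1/2}$ gives a removable set of non-$\sigma$-finite $\HH^n$ measure. The choice $\theta_k\approx k^{-1}$ gives a non-removable set with $\sum_k\theta_k=\infty$.

\subsection*{Structure of the paper}
Section \ref{s2} concerns measures only and contains the square function estimate. Section \ref{s3} contains the estimates for the nonlinear potential at a single scale. In Section \ref{s4} we sum over the scales and prove the two main lemmas. These are stated for measures with bounded density, and Section \ref{s5} reduces matters to that case. The theorems and their corollaries are proved in Section \ref{s6}.

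\section{Preliminaries and notation}\label{s2}

\subsection*{General notation}
\begin{itemize}
\item Balls are open, and planes are hyperplanes unless a dimension is given. Implicit constants depend only on $d$, unless we say otherwise. We fix $\eta=1/8$, $K=4d$ and $\D=\{2^k:k\in\mathbb Z\}$.
\item A measure is \emph{admissible} if it has a bounded, non-negative, compactly supported density. In Sections \ref{s2}--\ref{s4}, $\nu$ is admissible and we omit it from subscripts.
\item We write
\[
\NN(\nu)=\int J_\nu\,d\nu+\theta^*(\nu)^2\|\nu\|,\qquad
[\nu]=\theta^*(\nu)+\sup_{\supp\nu}J_\nu^{1/2}.
\]
Then $\NN(\nu)\le[\nu]^2\|\nu\|$, and $\nu\le c\mu$ implies $[\nu]\le c[\mu]$.
\item We put $P(x,r)=\sup_{R\ge r}(r/R)^\eta\theta(x,R)$. Note that $P(x,r)\approx P(y,s)$ if $|x-y|\lesssim r\approx s$.
\item A \emph{bump} on a ball $B$ of radius $r$ is an $r^{-1}$-Lipschitz function that vanishes off $B$.
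\end{itemize}

We use the following two deep results as black boxes. The first is \cite[Theorem 1.1]{DT24}. The second is the Main Lemma of \cite{Gi19}, written in homogeneous form.

\begin{theorem}\label{cited}
Let $\nu$ be admissible.
\begin{enumerate}
\item[(a)] $\NN(\nu)\lesssim\|\mathcal R\nu\|_{L^2(\nu)}^2+\theta^*(\nu)^2\|\nu\|$.
\item[(b)] If $k$ is odd, $C^2$ off the origin, and $|\nabla^jk(x)|\le|x|^{-n-j}$ for $0\le j\le2$, then $\|k*\nu\|_{L^2(\nu)}^2\lesssim\NN(\nu)$.
\end{enumerate}
\end{theorem}

\subsection*{Flat measures}
A \emph{flat measure} is $\lambda=c\HH^n|_L$, where $c\ge0$ and $L$ is a plane. The function $m_\lambda=-\frac c2\dist(\cdot,L)$ satisfies $-\Delta m_\lambda=\lambda$. For a signed measure $\mu$ and $B=B(x,r)$, let
\[
d_B(\mu)=r^{-n}\sup\Bigl\{\Bigl|\int\vp\,d\mu\Bigr|:\vp\text{ is a bump on }B\Bigr\}.
\]
We need three variants of the $\alpha$-numbers of Tolsa \cite{To09}:
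\[
\alpha_L(B)=\inf_{c\ge0}d_B(\nu-c\HH^n|_L),\quad
\alpha^\circ(B)=\inf_L\alpha_L(B),\quad
\alpha(x,r)=\inf_{L\ni x}\alpha_L(B).
\]
All three are at most $\theta(x,r)$. We also write $\alpha^\circ(x,r)$ for $\alpha^\circ(B)$.

\begin{lemma}\label{flat}
Let $B$ be a ball of radius $r$.
\begin{enumerate}
\item[(a)] If $q$ is a linear combination of an affine function and the distances to two planes, then $\fint_Q|\nabla q|\lesssim\ell(Q)^{-1}\fint_{3Q}|q|$ for every cube $Q$.
\item[(b)] For every plane $L$, $\alpha_L(B)\lesssim\alpha^\circ(3B)+r^{-d}\int_{3B}\dist(\cdot,L)\,d\nu$.
\item[(c)] If $\lambda,\lambda'$ are flat, then on $B$ the function $m_\lambda-m_{\lambda'}$ is within $Cr\,d_{3B}(\lambda-\lambda')$ of an affine function.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Fubini's theorem it suffices to consider a unit interval $I$ and a continuous $q$ with at most three affine pieces in $3I$. On a piece of length at least $1/2$ we have $|q|\lesssim\int_{3I}|q|$. A shorter piece that meets $I$ lies between two such pieces, so the same bound holds on it. Finally, $\int_I|q'|\le6\sup_I|q|$.

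For the rest let $r=1$, $\lambda=c\HH^n|_L$, $\lambda'=c'\HH^n|_{L'}$ and $\lambda''=c'\HH^n|_L$. We claim that, if $L'$ meets $B$,
\begin{equation}\label{move}
\sup_{2B}|m_{\lambda'}-m_{\lambda''}|+d_{2B}(\lambda'-\lambda'')\lesssim\int_{2B}\dist(\cdot,L)\,d\lambda'.
\end{equation}
Let $s,s'$ be signed distances to $L,L'$, and let $H=\int_{2B\cap L'}|s|\,d\HH^n$. The affine function $s|_{L'}$ and its gradient are $O(H)$ on $2B\cap L'$. Hence $s=s\circ\Pi'+ts'$, where $\Pi'$ is the projection onto $L'$ and $0\le1-|t|\lesssim H$. So $\bigl||s|-|s'|\bigr|\lesssim H$ on any fixed dilate of $B$. This bounds the first term in \eqref{move}. The second is bounded by integrating by parts and using (a).

(b) If $L$ misses $B$, then every bump on $B$ is bounded by $\dist(\cdot,L)$, and we take $c=0$. Otherwise, for any flat $\lambda'$, testing against a cut-off of $\dist(\cdot,L)$ gives
\[
\int_{2B}\dist(\cdot,L)\,d\lambda'\lesssim d_{3B}(\nu-\lambda')+\int_{3B}\dist(\cdot,L)\,d\nu.
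\]
If $L'$ meets $B$ we apply \eqref{move}. If not, $d_B(\nu)=d_B(\nu-\lambda')$.

(c) We may assume that $L'$ meets $B$. With $\delta=d_{3B}(\lambda-\lambda')$, testing gives $\int_{2B}\min(1,\dist(\cdot,L))\,d\lambda'\lesssim\delta$. If $L$ misses $3B$, then $c'\lesssim\delta$ and $m_\lambda$ is affine on $B$. Otherwise \eqref{move} lets us replace $\lambda'$ by $\lambda''$, and $d_{2B}(\lambda-\lambda'')\lesssim\delta$. Now either $L$ misses $B$, so that $m_\lambda-m_{\lambda''}$ is affine on $B$, or $L$ meets $B$ and $|c-c'|\lesssim\delta$.
\end{proof}

For a function $g(x,r)\ge0$ define
\begin{gather*}
\wt g(x,r)=\sum_{s\in\D}\min\Bigl(\frac rs,\frac sr\Bigr)^\eta g(x,s),\qquad
\mathcal Ag(x,r)=\fint_{B(x,r)}g(\cdot,r)\,d\nu,\\
\tn g^2=\sum_{r\in\D}\int g(\cdot,r)^2\,d\nu .
\end{gather*}
Then $\wt g(x,s)\le\max(r/s,s/r)^\eta\,\wt g(x,r)$. Both operations are bounded for $\tn\cdot$, the second because the centered maximal operator is bounded on $L^2(\nu)$. All errors below will be measured by
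\[
a=(\alpha+\mathcal A\wt\alpha)^{\sim},
\]
which is defined for $x\in\supp\nu$. We have $\wt\alpha\le a$ and $\tn a\lesssim\tn\alpha$, and $\mathcal A\wt\alpha(x,r)\le a(x,r)$ for $r\in\D$.

\begin{lemma}\label{dens}
\begin{enumerate}
\item[(a)] For all $x$ and $t,t'>0$,
\[
\theta(x,t)\lesssim\theta(x,t')+\max(t/t',t'/t)^\eta\min\bigl(\wt\alpha(x,t),\wt\alpha(x,t')\bigr).
\]
In particular, $P\lesssim\theta+\wt\alpha$.
\item[(b)] If $\nu(B(x,R))>0$ and $s\le R/4$, then
\[
\int_{B(x,R/4)}\alpha^\circ(z,s)\,dz\lesssim R^d(s/R)^{1-\eta}\mathcal A\wt\alpha(x,R).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Theta(t)=t^{-n}\int(1-|y-x|/t)_+\,d\nu(y)$, so that $\theta(x,t/2)\lesssim\Theta(t)\le\theta(x,t)$. For a flat measure through $x$ this expression does not depend on $t$. Hence $|\Theta(t)-\Theta(t')|\lesssim\alpha(x,t)$ for $t/2\le t'\le t$. Now sum over the intermediate scales.

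(b) Let $h=(R/s)^\eta\,\wt\alpha(\cdot,R)$ and $z\in B(x,R/4)$. For $y\in B(z,2s)$ we have $\alpha^\circ(z,s)\lesssim\alpha(y,3s)\lesssim h(y)$. For $y\in B(z,s)$, part (a) gives $\theta(x,R)\lesssim\theta(y,2R)\lesssim\theta(z,2s)+h(y)$. Since $\alpha^\circ\le\theta$,
\[
\theta(x,R)\,\alpha^\circ(z,s)\lesssim\theta(z,2s)\,\alpha^\circ(z,s)+\theta(z,s)\inf_{B(z,s)}h\lesssim s^{-n}\int_{B(z,2s)}h\,d\nu .
\]
Integrate in $z$ and divide by $\theta(x,R)$.
\end{proof}

\subsection*{A square function estimate}
The next proof obtains translations by composing point reflections. This device is familiar from the study of locally symmetric measures; see \cite{DS93,JNT18}.

\begin{proposition}\label{pack}
We have $\tn\alpha^2\lesssim\NN(\nu)$.
\end{proposition}

\begin{proof}
Let $N=d+3$. Let $S(x,r)$ be the supremum of $r^{-n}|\int\psi((y-x)/r)\,d\nu(y)|$ over odd $\psi$ supported in $B(0,1)$ with $\|\psi\|_{C^N}\le1$. By Fourier expansion, such a $\psi$ equals $\sum_{k\in\mathbb Z^d\setminus\{0\}}c_k\psi_k$, where $|c_k|\lesssim|k|^{-N}$, $\psi_k(z)=\chi(z)\sin(k\cdot z)$, and $\chi$ is a fixed even cut-off. The finite sums $\sum_{r\in\D}\pm r^{-n}\psi_k(\cdot/r)$ satisfy the bounds in Theorem \ref{cited}(b) up to a factor $C|k|^2$. Averaging over the signs and summing in $k$ gives $\tn S^2\lesssim\NN(\nu)$.

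Let $0<\iota<1$, let $B$ be a ball of radius $r\in\D$, and let $B^*=256B$. We will prove
\begin{equation}\label{packloc}
\int_B\alpha(\cdot,r)^2d\nu\le C\iota^2\int_{B^*}\wt\alpha(\cdot,r)^2d\nu+C_\iota\int_{B^*}\bigl(S(\cdot,32r)^2+(\beta^2\theta)(\cdot,512r)\bigr)d\nu .
\end{equation}
Summing over covers with bounded overlap, and then over $r$, gives $\tn\alpha^2\le C\iota^2\tn\alpha^2+C_\iota\NN(\nu)$. Since $\nu$ is admissible, $\tn\alpha\le\tn\theta<\infty$, and the proposition follows.

\emph{Reduction.} Let $B=B(0,1)$ and $m=\nu(B^*)>0$. Let $L$ minimize $b^2=\fint_{B^*}\dist(\cdot,L)^2d\nu$, and let $\Pi$ be the projection onto $L$. Put
\[
A^2=\fint_{B^*}\wt\alpha(\cdot,1)^2d\nu,\qquad e=mb+\Bigl(\fint_{B^*}S(\cdot,32)^2d\nu\Bigr)^{1/2}.
\]
The last integral in \eqref{packloc} is $\gtrsim me^2$. Since $\alpha^\circ(60B)\lesssim\wt\alpha(y,1)$ for all $y\in B^*$, Lemma \ref{flat}(b) gives
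\begin{equation}\label{crude}
\alpha_L(20B)\lesssim A+e.
\end{equation}
For $x\in B$ we have $\alpha(x,1)\lesssim\alpha_L(2B)+m\dist(x,L)$. This is trivial if $\dist(x,L)\ge1/2$. Otherwise the best constant $c$ for $\alpha_L(2B)$ is $O(m)$, and we translate $L$ to $x$. So the left side of \eqref{packloc} is $\lesssim\nu(B)\alpha_L(2B)^2+me^2$. By \eqref{crude} we may assume $\nu(B)\ge\iota^2m$, and it suffices to show
\begin{equation}\label{goal}
\alpha_L(2B)\le C\iota A+C_\iota e .
\end{equation}
We may assume that $L$ meets $2B$, since otherwise $\alpha_L(2B)\le mb$. We use small parameters $\tau\gg\rho\gg\delta$, chosen in this order in terms of $\iota$.

\emph{Choice of points.} Let $Y$ be the set of $y\in B$ with $\wt\alpha(y,1)\le3A/\iota$, $S(y,32)\le3e/\iota$ and $\dist(y,L)\le3b/\iota$. By Chebyshev's inequality, $\nu(Y)\ge\frac23\iota^2m$. If $3b/\iota\ge\delta$, then $\alpha_L(2B)\le m\le3e/(\iota\delta)$ and we are done. So we assume that $Y$ lies within $\delta$ of $L$. Choose $Y'\subset Y$ such that $\nu(Y')\gtrsim\rho^n\iota^2m$ and $\Pi(Y')$ lies in a ball of radius $\rho$.

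Suppose that $\Pi(Y')$ lies within $\delta$ of an $(n-1)$-plane. Then $Y'$ is covered by $C(\rho/\delta)^{n-1}$ balls of radius $\delta$ centered in $Y'$. For one of the centers $y$, Lemma \ref{dens}(a) gives
\[
\iota^2m\rho/\delta\lesssim\theta(y,\delta)\lesssim m+\delta^{-\eta}A/\iota .
\]
For $\delta$ small this forces $m\le\iota A$, and \eqref{goal} follows. In the remaining case there are $y_0,\dots,y_n\in Y'$ such that each $\Pi y_i$ is at distance at least $\delta$ from the affine span of the previous ones. Put $h_i=2(\Pi y_i-\Pi y_0)$, so that $|h_i|\le4\rho$.

\emph{Translations.} Let $\psi\in C_c^N(20B)$. The function $\psi-\psi(2y_i-\cdot)$ is odd about $y_i$. Reflect about $y_i$, then about $y_0$, and use $|h_i-2(y_i-y_0)|\lesssim b/\iota$. This gives
\[
\Bigl|\int(\psi(\cdot\pm h_i)-\psi)\,d\nu\Bigr|\lesssim\iota^{-1}e\,\|\psi\|_{C^N}.
\]
A vector $h$ parallel to $L$ with $|h|\le3$ equals $\sum t_ih_i$ with $|t_i|\le C_\delta$. Following the points $\sum\lfloor st_i\rfloor h_i$, $0\le s\le1$, we get within $C\rho$ of $h$ in $C_\delta$ steps $\pm h_i$, while staying within $C\rho$ of the segment $[0,h]$. For the remaining translation we use \eqref{crude} and the invariance of $\HH^n|_L$. Thus
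\begin{equation}\label{trans}
\Bigl|\int(\psi(\cdot+h)-\psi)\,d\nu\Bigr|\le(C\rho A+C_\delta e)\|\psi\|_{C^N}\qquad\text{for }\psi\in C_c^N(5B).
\end{equation}

\emph{Lipschitz test functions.} Identify $L$ with $\R^n$, with origin $\Pi0$. For a function $f$ on $L$ put $f^\#(y)=f(\Pi y)\zeta(\dist(y,L))$, where $\zeta$ is smooth, equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. Let $\vartheta\ge0$ be a smooth radial function with integral $1$, supported in the unit ball of $L$, and let $c=\int\vartheta^\#d\nu$. Given a bump $\vp$ on $2B$, the function $f=\vp|_L-(\int_L\vp)\vartheta$ has mean zero, and
\[
\int\vp\,d(\nu-c\HH^n|_L)=\int f^\#d\nu+O(mb).
\]
Let $f_1=f*\vartheta_\tau$, where $\vartheta_\tau=\tau^{-n}\vartheta(\cdot/\tau)$. Since
\[
f_1=\int\vartheta(h)\bigl(f_1-f_1(\cdot-h)\bigr)dh+\int f_1(h)\bigl(\vartheta(\cdot-h)-\vartheta\bigr)dh,
\]
\eqref{trans} gives $|\int f_1^\#d\nu|\le C_\tau(\rho A+C_\delta e)$.

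By Newton's theorem in $\R^n$, $\delta_0-\vartheta=\Delta k$ with $k\in W^{1,1}$ compactly supported. So $f-f_1=\dv\Psi$, where $\Psi=\tau^2k_\tau*\nabla f$ satisfies $|\Psi|\lesssim\tau^2$ and $|\nabla\Psi|\lesssim\tau$. Let $\{\chi_j\}$ be a smooth partition of unity of $L$ at scale $\tau$, with centers $z_j$. The functions
\[
\psi_j=\dv(\chi_j\Psi)=\chi_j(f-f_1)+\nabla\chi_j\cdot\Psi
\]
add up to $f-f_1$. They are $C$-Lipschitz, have mean zero, and vanish off $B(z_j,C\tau)$. Replacing $\zeta$ by $\zeta(\cdot/\tau)$ in all the $\psi_j^\#$ costs $O(mb)$ in total. Hence, by Lemmas \ref{flat}(b) and \ref{dens}(b),
\begin{align*}
\Bigl|\int(f-f_1)^\#d\nu\Bigr|&\lesssim mb+\sum_j\tau^d\alpha_L(B(z_j,C\tau))\\
&\lesssim mb+\int_{6B}\alpha^\circ(z,C'\tau)\,dz\lesssim e+\tau^{1-\eta}A .
\end{align*}
Choosing $\tau^{1-\eta}\le\iota$ and $C_\tau\rho\le\iota$ gives \eqref{goal}.
\end{proof}

\section{Estimates for the gradient of the nonlinear potential}\label{s3}

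\subsection{The potential and its stress--energy tensor}
In Sections \ref{s3}--\ref{s5} we assume that
\begin{equation}\label{class}
F=\tfrac12|\xi|^2+\ve^2G,\qquad G\in C^2(\R^d),\quad G(0)=0,\quad DG(0)=0,\quad\|D^2G\|\le1.
\end{equation}
Here $\ve$ is a small dimensional constant. Implicit constants do not depend on $\ve$ or $G$.

Let $v$ be the Newtonian potential of $\nu$ (logarithmic if $d=2$). Then $-\Delta v=\nu$, and $\nabla v$ is a constant multiple of $\mathcal R\nu$. The operator $\mathcal S=\nabla\Delta^{-1}\dv$ is bounded on $L^{d/n,\infty}$ and on $L^{2d}$. By the contraction principle, there is a unique gradient $\nabla u$ in their intersection with $\nabla u=-\ve\mathcal S\bigl(DG(\nabla v+\ve\nabla u)\bigr)$. We call $w=v+\ve u$ the \emph{potential} of $\nu$. It satisfies
\[
-\Delta u=\ve\dv DG(\nabla w),\qquad-\dv DF(\nabla w)=\nu .
\]

Put $U=(v,u)$ and $Z=\nabla U$. If $Z'$ comes from another admissible measure $\nu'$, then $\|Z-Z'\|\lesssim\|\nabla v-\nabla v'\|$ in both spaces. Taking for $\nu'$ the translates of $\nu$, we get $Z\in W^{1,2d}(\R^d)\subset C^{1/2}(\R^d)$. The weak-type bound gives
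\begin{equation}\label{stab}
\int_{B(x,r)}|Z-Z'|\lesssim r\,\|\nu-\nu'\| .
\end{equation}

For an integrand $H$ let $T_H(\xi)=\xi\otimes DH(\xi)-H(\xi)\,\mathrm{Id}$, and write $T_0$ when $H=\frac12|\xi|^2$. The chain rule gives Noether's identity $\dv T_F(\nabla w)=-\nu\,\nabla w$. Given a constant $\zeta=(p_0,q_0)$, let $\xi_1=p_0+\ve q_0$ and $G_\zeta(\xi)=G(\xi_1+\xi)-G(\xi_1)-DG(\xi_1)\cdot\xi$. Apply the identity to $v-p_0\cdot x$ and to $w-\xi_1\cdot x$, subtract, and divide by $\ve$. For Lipschitz $\vp$ with compact support we obtain
\begin{equation}\label{noether}
\int\vp\,(Z-\zeta)\,d\nu=\int\mathcal T_\zeta(Z-\zeta)\nabla\vp\,dx,
\end{equation}
where
\[
\mathcal T_\zeta(p,q)=\Bigl(T_0(p),\ \frac{T_0(p+\ve q)-T_0(p)}\ve+\ve T_{G_\zeta}(p+\ve q)\Bigr).
\]
Uniformly in $\ve$ and $\zeta$,
\begin{equation}\label{quad}
|\mathcal T_\zeta(Y)-\mathcal T_\zeta(Y')|\lesssim|Y-Y'|\,(|Y|+|Y'|).
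\end{equation}

\subsection{Freezing the gradient}
A \emph{model} is a map $M=\ell+(m_\lambda,b\,m_\lambda)$, where $\ell\colon\R^d\to\R^2$ is affine, $\lambda$ is flat and $|b|\le1$. Fix a smooth probability density $\varrho$ supported in $B(0,1)$. Write $Z_r=Z*\varrho_r$ and $Z_0=Z$.

\begin{lemma}\label{frozen}
\begin{enumerate}
\item[(a)] For all $x$ and $r$, $\fint_{B(x,r)}|Z-Z_r(x)|\lesssim P(x,r)$.
\item[(b)] For $x\in\supp\nu$ and $r>0$ there is a model $M$ with $\fint_{B(x,r)}|Z-\nabla M|\lesssim a(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove both parts together. For (b), let $M$ range over all models and put $\gamma=\alpha^\circ$, $\Lambda=a(x,r)$. For (a), allow only the flat measure $0$ and put $\gamma=\theta$, $\Lambda=P(x,r)$. For $B=B(z,s)$ define
\[
e_1(B)=e_1(z,s)=\inf_M\fint_B|Z-\nabla M|,\qquad e_0(B)=e_0(z,s)=\inf_M\frac1s\fint_B|U-M| .
\]

\emph{Step 1.} We show that, for $\delta\le1/6$,
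\begin{equation}\label{decay}
e_0(\delta B)\le(C\delta+C_\delta\ve)\,e_1(B)+C_\delta\gamma(B).
\end{equation}
Let $B$ have radius $1$. Take a model $M=(M_1,M_2)$ with data $\lambda,b$, and a flat measure $\lambda'$. Put $e=\fint_B|Z-\nabla M|$ and $g=d_B(\nu-\lambda')$. After adding a constant to $M$, we have $\fint_B|U-M|\lesssim e$. Integration by parts gives
\[
d_B(\nu-\lambda)+d_B(-\Delta u-b\lambda)\lesssim e .
\]
The field $DG(\nabla M_1+\ve\nabla M_2)$ is constant on each side of the plane of $\lambda$, and its jump is at most twice the density of $\lambda$. So $\ve$ times its divergence equals $b'\lambda$ with $|b'|\le2\ve$. The equation for $u$ now gives $d_B(-\Delta u-b'\lambda)\lesssim\ve e$.

It follows that $d_B(\lambda-\lambda')\lesssim e+g$ and $d_B(|b-b'|\lambda)\lesssim e$. By Lemma \ref{flat}(c), there is a model $M'$ with data $\lambda',b'$ such that $\int_{B/3}|U-M'|\lesssim e+g$. Moreover, $\Psi=-\Delta(U-M')$ satisfies $d_B(\Psi)\lesssim\ve e+g$.

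Let $\chi\in C_c^\infty(B)$ equal $1$ on $B/3$, and let $V$ be the Newtonian potential of $\chi\Psi$. Potentials of bounded functions on $B$ are Lipschitz, so by duality $\int_B|V|\lesssim\ve e+g$. The map $U-M'-V$ is harmonic in $B/3$. Hence it is within $C\delta^2(e+g)$ of an affine map on $\delta B$. Taking the infimum over $M$ and $\lambda'$ gives \eqref{decay}.

\emph{Step 2.} We show that
\begin{equation}\label{bern}
e_1(z,s)\lesssim\sum_{j\ge0}\fint_{B(z,Ks)}e_0(y,2^{-j}Ks)\,dy .
\end{equation}
Let $Q$ be the cube with center $z$ and side $2s$. For each dyadic subcube $I$ of $Q$, choose $M_I$ almost minimizing $o_I=\ell(I)^{-1}\fint_{3I}|U-M_I|$. If $\hat I$ is the parent of $I$, Lemma \ref{flat}(a) gives $\fint_I|\nabla M_I-\nabla M_{\hat I}|\lesssim o_I+o_{\hat I}$. Comparing $M_I$ in the same way with a first order Taylor polynomial of $U$, we see that $\fint_I|Z-\nabla M_I|\to0$ uniformly as $\ell(I)\to0$. Telescoping gives $\int_Q|Z-\nabla M_Q|\lesssim\sum_I|I|\,o_I$, and \eqref{bern} follows.

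\emph{Step 3.} Let $W(z)=r^{-d}(1+|z-x|/r)^{1/4-d}$, which is an $A_1$ weight with a dimensional constant. Put
\[
\bar e(s)=\int e_1(z,s)W(z)\,dz,\qquad\bar\gamma(s)=\int\gamma(z,s)W(z)\,dz .
\]
By \eqref{decay} and \eqref{bern}, with $s_j=2^{-j}Ks/\delta$,
\[
\bar e(s)\le\sum_{j\ge0}\bigl((C\delta+C_\delta\ve)\,\bar e(s_j)+C_\delta\bar\gamma(s_j)\bigr).
\]
Since $Z\in W^{1,2d}$ and $W\in L^{(2d)'}$, we have $\bar e(s)=O(\min(s,1))$. So $\sup_ss^{-1/2}\bar e(s)$ is finite. Choose $\delta$ small, then $\ve$ small, and absorb. This yields
\[
e_1(x,r)\lesssim\bar e(2r)\lesssim\sup_s(r/s)^{1/2}\bar\gamma(s).
\]

It remains to check that $\bar\gamma(s)\lesssim(s/r)^{1/2}\Lambda$. Let $R_0$ be the least element of $\D$ with $R_0\ge4\max(r,s)$. For $R\in\D$ with $R\ge R_0$,
\[
\int_{B(x,R/4)}\gamma(z,s)\,dz\lesssim R^d(s/R)^{7/8}(R/r)^{1/8}\Lambda .
\]
This follows from Lemma \ref{dens}(b) in case (b), and from Fubini's theorem in case (a). Summing over annuli, the complement of $B(x,R_0/4)$ contributes $O\bigl((s/R_0)^{7/8}(R_0/r)^{3/8}\Lambda\bigr)$ to $\bar\gamma(s)$. If $s\le r$, the same bound holds for the ball itself. If $s>r$, then $\gamma(\cdot,s)\lesssim(s/r)^{1/8}\Lambda$ on this ball, and the integral of $W$ over it is $O((s/r)^{1/4})$. All these terms are $O((s/r)^{1/2}\Lambda)$.
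\end{proof}

Part (a) implies
\begin{equation}\label{avg}
r|\nabla Z_r(x)|+|Z_s(y)-Z_r(x)|\lesssim P(x,r)\qquad\text{if }|x-y|\lesssim r\approx s .
\end{equation}
Together with \eqref{stab}, this gives
\begin{equation}\label{point}
|Z(x)|\lesssim\|\nu\|+\sum_{s\in\D,\ s\le1}P(x,s).
\end{equation}

\subsection{Testing against bumps}
The tensor is quadratic, so we first pass from $L^1$ to $L^2$.

\begin{lemma}\label{L2}
Let $B=B(z,r)$, let $Q$ be the cube with center $z$ and side $2r$, and let $\zeta=Z_r(z)$. Suppose that $P(z,r)\lesssim\Lambda$, and that $Z'$ is a field with $|Z'-\zeta|\lesssim\Lambda$ on $Q$. Then, for every bump $\vp$ on $B$,
\[
\Bigl|\int\vp\,(Z-\zeta)\,d\nu-\int\mathcal T_\zeta(Z'-\zeta)\nabla\vp\Bigr|\lesssim\frac\Lambda r\int_Q|Z-Z'|+\int_{KB}\wt\alpha(\cdot,r)\,d\nu .
\]
\end{lemma}

\begin{proof}
Let $Y=Z-Z'$. By \eqref{noether} and \eqref{quad}, it suffices to bound $r^{-1}\int_Q|Y|^2$ by the right side. Let $Y^*$ and $Y^\sharp$ be the dyadic maximal and sharp functions relative to $Q$. Since $\fint_Q|Y|\lesssim\Lambda$, the Fefferman--Stein inequality gives
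\[
\int_Q|Y|^2\lesssim\int_Q(Y^\sharp)^2+\Lambda\int_Q|Y| .
\]
We have $Y^\sharp\le2Y^*$. By Lemma \ref{frozen}(a), also $Y^\sharp\lesssim\Lambda+h$, where $h(y)=\sup_{j\ge0}\theta(y,2^{-j}r)$. Let $C_1$ be large. By the weak $(1,1)$ inequality, the set $\{h\le C_1\Lambda\}$ contributes at most $\int_Q\min(2Y^*,C\Lambda)^2\lesssim\Lambda\int_Q|Y|$.

Now let $y\in Q$ and $t=2^{-j}r$ satisfy $\theta(y,t)>C_1\Lambda$. For $x\in B(y,t)$, Lemma \ref{dens}(a) gives $\theta(y,t)\lesssim\theta(x,2t)\lesssim\Lambda+2^{j\eta}\wt\alpha(x,r)$, and the term $\Lambda$ can be absorbed. Hence
\[
\theta(y,t)^2\lesssim2^{j\eta}t^{-n}\int_{B(y,t)}\wt\alpha(\cdot,r)\,d\nu .
\]
Integrating in $y$ and summing in $j$, we get $\int_{Q\cap\{h>C_1\Lambda\}}h^2\lesssim r\int_{KB}\wt\alpha(\cdot,r)\,d\nu$.
\end{proof}

Let $x\in\supp\nu$. We call $(x,r)$ \emph{regular} if $a(x,r)\le\theta(x,r)$. By Lemma \ref{dens}(a), $P(x,r)\approx\theta(x,r)$ for regular pairs, and $P(x,r)\lesssim a(x,r)$ for the others. For a regular pair, let $X(x,r)$ be the mean of $Z$ with respect to the measure $(2-|y-x|/r)_+\,d\nu(y)$. For the other pairs, let $X(x,r)=Z_r(x)$.

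\begin{lemma}\label{test}
Let $x,x'\in\supp\nu$ with $|x-x'|\lesssim r\approx r'$, and let $\vp$ be a bump on any ball $B$ of radius $r$. Then
\begin{gather}
|X(x,r)-Z_r(x)|\lesssim P(x,r),\label{X1}\\
|X(x,r)-X(x',r')|\lesssim a(x,r)+a(x',r),\label{X2}\\
\Bigl|\int\vp\,\bigl(Z-X(\cdot,r)\bigr)\,d\nu\Bigr|\lesssim\int_{2KB}a(\cdot,r)\,d\nu .\label{X3}
\end{gather}
\end{lemma}

\begin{proof}
We apply Lemma \ref{L2} twice. First let $B=B(z,r)$, and let $Z'$ be the field of $\nu'=\nu|_{\R^d\setminus KB}$. For $y\in Q$ and $s\le r$ we have $P_{\nu'}(y,s)\lesssim(s/r)^\eta P(z,r)$. So \eqref{avg} and \eqref{stab} give $|Z'-Z_r(z)|\lesssim P(z,r)$ on $Q$. The integral involving $\mathcal T_\zeta(Z'-\zeta)$ vanishes, by \eqref{noether} for $\nu'$. Using \eqref{stab} again, we get
\begin{equation}\label{t1}
\Bigl|\int\vp\,(Z-Z_r(z))\,d\nu\Bigr|\lesssim P(z,r)\,\nu(KB)+\int_{KB}a(\cdot,r)\,d\nu .
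\end{equation}

Next let $(x,r)$ be regular, and let $k\ge2$ be a fixed constant. We claim that \eqref{X1} holds and that, for every bump $\psi$ on $B(x,kr)$,
\begin{equation}\label{t2}
\Bigl|\int\psi\,(Z-X(x,r))\,d\nu\Bigr|\lesssim_ka(x,r)\,\nu(B(x,r)).
\end{equation}
Write $\Lambda=\theta(x,r)$, $a=a(x,r)$ and $\zeta=Z_{kr}(x)$. Let $B'=B(x,Kkr)$, and let $Q$ be the cube with center $x$ and side $2kr$. Lemma \ref{frozen}(b) provides a model $M$, with flat measure $\lambda=c\HH^n|_L$, such that $\fint_{B'}|Z-\nabla M|\lesssim a$. Then $d_{B'}(\nu-\lambda)\lesssim a$, so $c\lesssim\Lambda$ if $L$ meets $Q$. In all cases $|\nabla M-\zeta|\lesssim\Lambda$ on $Q$.

On $Q$, the field $\mathcal T_\zeta(\nabla M-\zeta)$ is constant on each side of $L$, with a jump $O(c\Lambda)$. So there is a constant $\zeta'=O(\Lambda)$, independent of $\psi$, such that
\[
\int\mathcal T_\zeta(\nabla M-\zeta)\nabla\psi=\zeta'\int\psi\,d\lambda=\zeta'\int\psi\,d\nu+O(\Lambda ar^n).
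\]
Also $\int_{B'}\wt\alpha(\cdot,r)\,d\nu\lesssim\Lambda ar^n$, because $\mathcal A\wt\alpha\le a$ at dyadic radii. Lemma \ref{L2} with $Z'=\nabla M$ now gives \eqref{t2} with $\zeta+\zeta'$ in place of $X(x,r)$. Applying this to the weight that defines $X(x,r)$, we get $|X(x,r)-\zeta-\zeta'|\lesssim a$. This proves the claim, and hence \eqref{X1} for all pairs.

We turn to \eqref{X2}. If one of the two pairs is not regular, then $P(x,r)\lesssim a(x,r)+a(x',r)$, and we use \eqref{X1} and \eqref{avg}. If both are regular, we apply \eqref{t2} at both pairs to a single $\psi\ge0$ which is $\gtrsim1$ on $B(x,r)\cup B(x',r')$.

For \eqref{X3} we may assume $\nu(B)>0$. For $i=1,2$, choose $x_i\in iKB\cap\supp\nu$ at which $a(\cdot,r)$ is at most twice its infimum over that set. By \eqref{X2}, it suffices to prove \eqref{X3} with $X(\cdot,r)$ replaced by one of the constants $X(x_i,r)$.

If some $(x_i,r)$ is not regular, then $P(z,r)\lesssim a(x_i,r)\lesssim a(\cdot,r)$ on $KB\cap\supp\nu$, and we use \eqref{t1} and \eqref{avg}. If both pairs are regular, we use \eqref{t2} at $x_2$, together with
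\[
\nu(B(x_2,r))\lesssim r^nP(x_1,r)\lesssim\nu(B(x_1,r))\le\nu(2KB).\qedhere
\]
\end{proof}

\section{The Main Lemmas}\label{s4}

\begin{lemma}[Main Lemma I]\label{ML1}
Let $\nu$ be admissible, with potential $w$.
\begin{enumerate}
\item[(a)] The estimate \eqref{key} holds, and
\[
\NN(\nu)\approx\|\nabla w\|_{L^2(\nu)}^2+\theta^*(\nu)^2\|\nu\| .
\]
\item[(b)] Let $B_0=B(x_0,r_0)$. If $[\nu|_{B(x_0,R)}]\le\Lambda(R/r_0)^{\eta/2}$ for all $R\ge r_0$, then
\[
\int_{B_0}\sup_{0\le s\le r_0}|Z_s-Z_{r_0}|^2\,d\nu\lesssim\Lambda^2\,\nu(4KB_0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, for any ball $B_0$ of radius $r_0\in\D$,
\begin{equation}\label{max}
\int_{B_0}\sup_{s\le r_0}|Z_s-Z_{r_0}|^2d\nu\lesssim\int_{KB_0}\Bigl(\sup_{s\le r_0}P(\cdot,s)^2+\sum_{r\in\D,\,r\le r_0}a(\cdot,r)^2\Bigr)d\nu .
\end{equation}
As in \cite{NTV03} we use a random lattice, namely the dyadic lattice translated by a uniformly distributed vector in $[0,r_0)^d$. Let $\mathbb E_r$ be the conditional expectation with respect to $\nu$ and the cubes of side $r\le r_0$. For $x$ in such a cube $Q$, put
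\[
b_r(x)=\bigl(r/\dist(x,\partial Q)\bigr)^\eta a(x,r).
\]
Since $2\eta<1$, the mean of $b_r(x)^2$ over the lattices is $\lesssim a(x,r)^2$.

Take a Whitney partition of unity $\{\vp_i\}$ of the interior of $Q$. Each $\vp_i$ is a bounded multiple of a bump on a ball $B_i$ of radius $s_i\in\D$. The balls $2KB_i$ lie in $Q$ and have bounded overlap, and $\dist(\cdot,\partial Q)\approx s_i$ on $2KB_i$. By \eqref{X2}, $|X(x,s_i)-X(x,r)|\lesssim(r/s_i)^\eta a(x,r)$. Applying \eqref{X3} to each $\vp_i$ and summing, we get
\[
\Bigl|\int_Q\bigl(Z-X(\cdot,r)\bigr)d\nu\Bigr|\lesssim\int_Qb_r\,d\nu .
\]
Put $c_r=b_r+\mathbb E_rb_r$. Then \eqref{X2} gives
\[
|\mathbb E_rZ-X(\cdot,r)|\lesssim c_r,\qquad|\mathbb E_{r/2}Z-\mathbb E_rZ|\lesssim c_r+c_{r/2}.
\]
The cubes of side $r_0$ that meet $B_0$ lie in $KB_0$. On these cubes, orthogonality and Doob's inequality yield
\[
\int_{B_0}\sup_{r\in\D,\,r\le r_0}|X(\cdot,r)-X(\cdot,r_0)|^2d\nu\lesssim\sum_{r\le r_0}\int_{KB_0}b_r^2\,d\nu .
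\]
Averaging over the lattices, and using \eqref{X1} and \eqref{avg}, we obtain \eqref{max}.

(a) Let $r_0\to\infty$ in \eqref{max}. By Proposition \ref{pack}, $\|Z\|_{L^2(\nu)}^2\lesssim\NN(\nu)$. This bounds $\nabla w$, and it gives $\|\nabla w-\nabla v\|_{L^2(\nu)}^2\lesssim\ve^2\NN(\nu)$. Theorem \ref{cited}(a) now gives \eqref{key}, and also
\[
\NN(\nu)\lesssim\|\nabla w\|_{L^2(\nu)}^2+\theta^*(\nu)^2\|\nu\|+\ve^2\NN(\nu).
\]
Since $\nu$ is admissible, $\NN(\nu)<\infty$, and the last term can be absorbed.

(b) By scaling, let $r_0=1$. Split $\alpha=\alpha'+\alpha''$, where $\alpha'$ is the restriction of $\alpha$ to the pairs with $B(y,s)\subset4KB_0$. Split $a=a'+a''$ accordingly. Proposition \ref{pack} for $\nu|_{4KB_0}$ gives $\tn{a'}^2\lesssim\tn{\alpha'}^2\lesssim\Lambda^2\nu(4KB_0)$.

Next, $\alpha''(y,s)\le\theta(y,s)\le\Lambda(1+s+|y-x_0|)^{\eta/2}$, and $\alpha''(y,s)=0$ if $y\in2KB_0$ and $s\le1$. Hence $(\alpha''+\mathcal A\wt{\alpha''})(x,s)\lesssim\Lambda s^{\eta/2}$ for $x\in KB_0\cap\supp\nu$ and all $s>0$. For these $x$ and $r\le1$, it follows that $a''(x,r)\lesssim\Lambda r^{\eta/2}$ and $P(x,r)\lesssim\Lambda$. Now apply \eqref{max}.
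\end{proof}

Let $\sigma=1/64$. A \emph{modulus} is a non-decreasing function $\omega\colon(0,\infty)\to(0,1]$ such that $t^{-\sigma}\omega(t)$ is non-increasing.

\begin{lemma}[Main Lemma II]\label{ML2}
There is $c_0=c_0(d)>0$ with the following property. Let $\mu$ be admissible, let $\omega$ be a modulus with $\inf\omega>0$, and suppose that
\[
[\mu|_{B(x,t)}]\le c_0\,\omega(t)^2\qquad\text{for all $x$ and $t$.}
\]
Then there is a measure $\nu\le\mu$ with $\|\nu\|\ge\|\mu\|/4$ whose potential satisfies
\[
|\nabla w|\le1,\qquad|\nabla w(x)-\nabla w(y)|\lesssim\omega(|x-y|).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the measure.} Given a continuous $g\colon\supp\mu\to[0,1]$, let $w$ be the potential of $g\mu$. Put $A(x,t)=\nabla w*\varrho_t(x)$ and $A(x,0)=\nabla w(x)$. For $r\ge0$ define
\[
f(x,r)=\Bigl(1-\sup_{r\le s<t}\frac{|A(x,s)-A(x,t)|}{\omega(t)}\Bigr)_+ .
\]
The fields $\nabla w$ are bounded in $C^{1/2}(\R^d)$. They depend continuously on $g$ in $L^{2d}$, and hence in $L^\infty$. By Schauder's fixed point theorem we can choose $g$ with $g=f(\cdot,0)$ on $\supp\mu$. Let $\nu=g\mu$.

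The function $f$ is continuous, non-decreasing in $r$, and tends to $1$ uniformly as $r\to\infty$. For $0\le r'<r$, with $\omega(0)=\inf\omega$,
\begin{equation}\label{fdiff}
f(x,r)-f(x,r')\le\omega(r')^{-1}\osc_{[r',r]}A(x,\cdot).
\end{equation}

\emph{Step 2: slow variation.} We claim that, for all $x$ and all $r>0$,
\begin{gather}
|f(y,s)-f(x,r)|\le(1-2^{-\sigma})f(x,r)\quad\text{if }|y-x|\le r,\ \ r/2\le s\le r,\label{slow}\\
[\nu|_{B(x,R)}]\lesssim c_0\,\omega(r)^2f(x,r)\,(R/r)^{3\sigma}\quad\text{if }R\ge r .\label{size}
\end{gather}
The bound \eqref{slow} holds for large $r$. Assume it for all radii at least $2r$. Then $f(x,R)\lesssim(R/r)^\sigma f(x,r)$, and $\nu\le2f(x,R)\mu$ on $B(x,R)$ for $R\ge2r$. This gives \eqref{size}.

Since $3\sigma<\eta/2$, we get $P(x,t)\lesssim c_0\omega(r)^2f(x,r)(t/r)^{3\sigma}$ for $t\ge r$. By \eqref{avg},
\[
\sup_{t\ge r}|A(y,t)-A(x,t)|+\osc_{[r/2,r]}A(y,\cdot)\lesssim c_0\,\omega(r)^2f(x,r).
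\]
So the left side of \eqref{slow} is $O(c_0f(x,r))$. For $c_0$ small this closes the induction.

By \eqref{slow}, $f(x,r)>0$ for all $r>0$. Hence $|\nabla w(x)-A(x,t)|\le\omega(t)$ for all $t$. Letting $t\to\infty$ gives $|\nabla w|\le1$. Taking $t=|x-y|$ and using \eqref{avg} gives the modulus of continuity.

\emph{Step 3: the mass.} Let $K_1=8K$, and call a ball $B$ \emph{doubling} if $\mu(K_1B)\le K_1^{d+1}\mu(B)$. We claim that every doubling ball $B=B(x_0,r)$ satisfies
\begin{equation}\label{mass}
\nu(B)\ge\tfrac14f_0\,\mu(B),\qquad f_0=f(x_0,r).
\end{equation}
Letting $r\to\infty$ then finishes the proof.

By \eqref{slow}, $f_0\ge cr^\sigma$ for $r\le1$. By \eqref{fdiff}, $f(y,r)-f(y,0)\le Cr^{1/2}$. Here $c$ and $C$ depend on $\mu$ and $\omega$. So \eqref{mass} holds for all sufficiently small $r$. We now assume it for radii at most $r/2$ and prove it for $r$. Put
\[
Y=\{x\in B:f(x,0)<f_0/2\},\qquad Y'=\{y\in2B:f(y,0)<0.6f_0\}.
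\]
It suffices to show that $\mu(Y)\le\mu(B)/2$.

For $x\in Y$, choose $s$ with $f(x,s)=f_0/2$. By \eqref{slow}, $s<r/2$. For $\mu$-a.e.\ $x$, Lebesgue's differentiation theorem shows that there is a least $i\ge0$ for which $B_x=B(x,s')$, $s'=K_1^{-i}s$, is doubling. By minimality, $\theta_\mu(x,t)\lesssim(t/s)^2\theta_\mu(x,s)$ for $s'\le t\le s$. Also $\nu\le f_0\mu$ on $B(x,s)$. With \eqref{size} this gives
\[
P(x,t)\lesssim c_0\,\omega(s)^2f_0\,(t/s)^\eta,\qquad s'\le t\le s .
\]
Apply \eqref{fdiff} and \eqref{avg} on dyadic ranges, and use $\omega(t)\ge(t/s)^\sigma\omega(s)$. We get $f(x,s)-f(x,s')\lesssim c_0f_0$, so $f(x,s')\ge0.4f_0$. The induction hypothesis gives $\nu(B_x)\ge f_0\mu(B_x)/10$. Moreover $B_x\subset Y'$, by \eqref{slow}. By Besicovitch's covering theorem,
\begin{equation}\label{YY}
f_0\,\mu(Y)\lesssim\nu(Y').
\end{equation}

To estimate $\nu(Y')$, let $t_j$ be the largest $t\le r$ with $\omega(t)=2^{-j}\omega(r)$, for those $j\ge0$ for which it exists. Let $y\in Y'$. There are $s<t$ with $|A(y,s)-A(y,t)|>(1-0.6f_0)\,\omega(t)$. By \eqref{slow}, $f(y,r)\ge0.9f_0$, so $s<r$. If $t\ge r$, then $|A(y,s)-A(y,r)|\ge0.3f_0\,\omega(r)$. If $t<r$, take the largest $j$ with $t\le t_j$; then $\omega(t)\ge\omega(t_j)/2$. In both cases, for some $j$,
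\[
\sup_{s\le t_j}|A(y,s)-A(y,t_j)|\ge f_0\,\omega(t_j)/10 .
\]
For each $j$, cover $2B$ by the balls of radius $t_j$ centered at a maximal $t_j$-separated subset of $2B$. By \eqref{size}, Lemma \ref{ML1}(b) applies to each of them with $\Lambda\approx c_0\,\omega(t_j)^2f_0$. Chebyshev's inequality gives
\[
\nu(Y')\lesssim c_0^2\sum_j\omega(t_j)^2\,\nu(K_1B)\lesssim c_0^2f_0\,\mu(K_1B)\lesssim c_0^2f_0\,\mu(B).
\]
With \eqref{YY} and $c_0$ small, we conclude that $\mu(Y)\le\mu(B)/2$.
\end{proof}

\section{The approximating measures}\label{s5}

We continue to assume \eqref{class}. We use freely the comparison principle, interior gradient estimates, and the basic theory of the obstacle problem; see \cite{GT01} and \cite[Chapter 3]{HKM93}.

\begin{lemma}\label{obst}
Let $\psi$ be Lipschitz on a ball $B$, and suppose that it solves \eqref{eq} in $B\setminus E$ but not in $B$. After possibly replacing $F$ by $F(-\,\cdot)$, there is a locally Lipschitz $w$ in $B$ such that $\nu=-\dv DF(\nabla w)$ is a non-zero positive measure with compact support in $E\cap B$. If $\psi\in C^1(B)$, then $\nu$ has zero density.
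\end{lemma}

\begin{proof}
Let $s$ be the solution in $B$ with the boundary values of $\psi$. Changing signs if necessary, we have $\max(\psi-s)=2\delta>0$. Let $w$ minimize $\int_BF(\nabla w)$ among the functions $w\ge\psi-\delta$ with these boundary values. Then $w$ is a continuous supersolution, and it is a solution off the contact set $\Sigma=\{w=\psi-\delta\}$. Since $w\ge s$, the set $\Sigma$ is compact in $B$. Since $w\ne s$, we have $\nu\ne0$.

In a ball compactly contained in $B\setminus E$, the solution with the boundary values of $w$ lies above $\psi-\delta$. By minimality it equals $w$. So $\supp\nu\subset E\cap\Sigma$.

Let $B'\Subset B$ be a ball that contains $\Sigma$. Let $C\ge\Lip\psi$ bound $|\nabla w|$ near $\partial B'$. For small $h$ consider the open set
\[
V=\{x\in B':w(x+h)>w(x)+C|h|\}.
\]
If $x+h\in\Sigma$, then $w(x+h)\le\psi(x)-\delta+C|h|\le w(x)+C|h|$, so $x\notin V$. Thus $w(\cdot+h)$ is a solution in $V$, and it equals the supersolution $w+C|h|$ on $\partial V$. By comparison $V$ is empty. So $w$ is Lipschitz in $B'$.

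Finally, let $\psi\in C^1$ and $x\in\Sigma$. For small $r$ there is an affine function $\ell$ with $w-\ell\ge0$ on $B(x,4r)$ and $(w-\ell)(x)=o(r)$. The function $w-\ell$ solves a linear uniformly elliptic equation in divergence form with datum $\nu$. The lower bound for its Green function \cite{LSW63} gives $r^{1-n}\nu(B(x,r))\lesssim(w-\ell)(x)=o(r)$.
\end{proof}

\begin{lemma}\label{approx1}
Let $w$ be Lipschitz near a point $x_0$, and suppose that $\nu=-\dv DF(\nabla w)\ge0$ and $x_0\in\supp\nu$. Then $\nu|_B$ is a Jones--Wolff measure for some ball $B$ centered at $x_0$.
\end{lemma}

\begin{proof}
By scaling, let $B=B(0,1)$ and let $w$ be Lipschitz in $6B$.

\emph{Extension.} Let $w_*=v_*+\ve u_*$ be the potential of the uniform measure on $B$ of mass $m$. By \eqref{point}, $|\nabla u_*|\lesssim m$ off $2B$. The function $v_*$ is radial, and it drops by a dimensional multiple of $m$ between the radii $2$ and $5$. Since $\ve$ is small,
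\[
\min_{\partial(2B)}w_*-\max_{\partial(5B)}w_*\gtrsim m .
\]
Take $m$ large and add a constant to $w_*$, so that $w_*>w$ on $\partial(2B)$ and $w_*<w$ on $\partial(5B)$. Let $W$ equal $w$ in $2B$, $\min(w,w_*)$ in $5B\setminus2B$, and $w_*$ elsewhere. This is a Lipschitz supersolution in $\R^d$. Its measure $\nu_0$ is supported in $\overline{5B}$, agrees with $\nu$ on $B$, and has $\theta^*(\nu_0)\lesssim\Lip W$. From now on constants may depend on $W$.

\emph{Regularization.} Let $H$ be the Hilbert space of $z\in W^{1,2}_{\rm loc}(\R^d)$ with
\[
\|z\|_H^2=\int|\nabla z|^2+\int_{10B}z^2<\infty .
\]
The measure $\nu_0$ defines a bounded positive functional on $H$, which depends only on $z|_{10B}$. For $0<t\le1$, strong monotonicity gives $z_t\in H$ with
\[
\int\bigl(DF(\nabla W)-DF(\nabla W-\nabla z_t)\bigr)\cdot\nabla\vp+\frac1t\int_{10B}z_t\vp=\langle\nu_0,\vp\rangle\quad\text{for all }\vp\in H .
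\]
Testing with $\min(z_t,0)$ shows that $z_t\ge0$. So $w_t=W-z_t$ satisfies
\[
-\dv DF(\nabla w_t)=\nu_t:=t^{-1}z_t\chi_{10B}\,dx\ge0,\qquad\|\nu_t\|=\|\nu_0\| .
\]
Testing with $z_t$ gives $\|\nabla z_t\|_2^2+t^{-1}\int_{10B}z_t^2\lesssim\langle\nu_0,z_t\rangle\lesssim\|z_t\|_H$. Hence $\|z_t\|_H\lesssim1$ and $\int_{10B}z_t^2\lesssim t$. It follows that $\langle\nu_0,z_t\rangle\to0$ as $t\to0$. So $\nabla z_t\to0$ in $L^2$, and $\nu_t\to\nu_0$ weakly.

The function $z_t$ is a subsolution of a linear uniformly elliptic equation whose datum is the divergence of a bounded field. So it is locally bounded, and $\nu_t$ is admissible. Let $w'$ be the potential of $\nu_t$. The field $\nabla(w_t-w')$ lies in $L^{d/n,\infty}+L^2$. By Liouville's theorem it equals $-\ve^2\mathcal S\bigl(DG(\nabla w_t)-DG(\nabla w')\bigr)$, and so it vanishes. Thus $w_t$ is the potential of $\nu_t$.

\emph{A uniform Lipschitz bound.} Test with $\chi^2z_t$, where $\chi$ is a cut-off supported in $\{5<|x|<10\}$. This gives
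\[
\int_{6<|x|<8}z_t^2\lesssim t\int_{10B}z_t^2\lesssim t^2 .
\]
By local boundedness of subsolutions, $z_t\le Ct$ near $\{|x|=7\}$. Testing with $(z_t-Ct)_+\chi_{\{|x|>7\}}$ extends this bound to $\{|x|\ge7\}$. So the density of $\nu_t$ is bounded there, and \eqref{point} gives $|\nabla w_t|\le C$ for $|x|\ge8$. We may take $C\ge\Lip W$.

In $10B$ we have $w_t-t\dv DF(\nabla w_t)=W$. For small $h$, subtract this equation from its translate by $h$, and test with $(w_t(\cdot+h)-w_t-C|h|)_+\chi_{9B}$. The test function must vanish. Hence $|\nabla w_t|\le C$ in $\R^d$, uniformly in $t$.

\emph{Conclusion.} We now have $\theta^*(\nu_t)\lesssim1$, and Lemma \ref{ML1}(a) gives $\int J_{\nu_t}d\nu_t\lesssim1$. Since balls are open, $\theta_\mu(x,r)$ and $\beta_\mu(x,r)$ are jointly lower semicontinuous in $(x,\mu)$. Fatou's lemma for weakly convergent measures gives $\int J_{\nu_0}d\nu_0<\infty$.
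\end{proof}

\begin{lemma}\label{approx2}
If $E$ supports a Jones--Wolff measure $\mu$, then there is a function $w$ on $\R^d$ with $|\nabla w|\le1$ such that $-\dv DF(\nabla w)$ is a non-zero positive measure on $E$. If $\mu$ has zero density, we can take $w\in C^1(\R^d)$.
\end{lemma}

\begin{proof}
Restrict $\mu$ to a compact set of positive measure on which $J_\mu$ is bounded. In the case of zero density, use Egorov's theorem to ensure also that $\sup_{r\le t}\theta_\mu(x,r)$ and $\int_0^t(\beta_\mu^2\theta_\mu)(x,r)\,dr/r$ tend to $0$ with $t$, uniformly on this set. Then $g(t)=\sup_x[\mu|_{B(x,t)}]$ is bounded and non-decreasing, and $g(0+)=0$ in the case of zero density. The formula
\[
\omega(t)^2=(\sup g)^{-1}\sup_{s>0}\min(1,t/s)^{2\sigma}g(s)
\]
defines a modulus, and $\omega(0+)=0$ if $g(0+)=0$.

For any compactly supported $\mu'$, the measure $\mu'_\tau=\mu'*\varrho_\tau$ satisfies $[\mu'_\tau]\lesssim[\mu']$. Indeed, $\theta^*(\mu'_\tau)\le\theta^*(\mu')$. Given $x\in\supp\mu'_\tau$, take $x'\in\supp\mu'$ with $|x-x'|\le\tau$. For $r\ge\tau$ we have $\theta_{\mu'_\tau}(x,r)\lesssim\theta_{\mu'}(x',3r)$ and
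\[
\beta_{\mu'_\tau}(x,r)^2\lesssim\beta_{\mu'}(x',3r)^2+(\tau/r)^2\theta^*(\mu').
\]
For $r<\tau$ we have $\beta_{\mu'_\tau}(x,r)^2\le\theta_{\mu'_\tau}(x,r)\lesssim(r/\tau)\theta^*(\mu')$.

Consequently $[\mu_\tau|_{B(x,t)}]\lesssim g(t+\tau)$. Multiply $\mu$ by a small constant independent of $\tau$. Then Lemma \ref{ML2} applies to $\mu_\tau$ with the modulus $\omega(\max(t,\tau))$. It gives measures $\nu_\tau\le\mu_\tau$ and potentials $w_\tau$, which we normalize by $w_\tau(0)=0$.

Along a sequence $\tau\to0$, we have $w_\tau\to w$ locally uniformly and $\nu_\tau\to\nu$ weakly. Here $\supp\nu\subset E$ and $\|\nu\|\ge\|\mu\|/4$. Testing the difference of two equations with a cut-off of $w_\tau-w_{\tau'}$ shows that the gradients converge in $L^2_{\rm loc}$. Hence $-\dv DF(\nabla w)=\nu$, $|\nabla w|\le1$, and $|\nabla w(x)-\nabla w(y)|\lesssim\omega(|x-y|)$ for a.e.\ $x,y$.
\end{proof}

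\section{The proof of Theorems \ref{thm1} and \ref{thm2}}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm2}]
Subtract $\xi_0\cdot x$ from $u$ and an affine function from $F$, and change variables by the matrix $D^2F(\xi_0)^{1/2}$. Invertible linear maps preserve Jones--Wolff measures and zero density, and they change $\rho$ by at most a fixed factor. So we may assume that $\xi_0=0$, $F(0)=0$, $DF(0)=0$ and $D^2F(0)=\mathrm{Id}$.

As $\rho\to0$, the functions $F_\rho(\xi)=\rho^{-2}F(\rho\xi)$ tend to $\frac12|\xi|^2$ in $C^2(B(0,3))$. Let $\chi\in C_c^\infty(B(0,3))$ equal $1$ on $B(0,2)$. For all small $\rho$, the integrand
\[
\tfrac12|\xi|^2+\chi(\xi)\bigl(F_\rho(\xi)-\tfrac12|\xi|^2\bigr)
\]
has the form \eqref{class}. If $|\nabla u|\le\rho$, its Euler--Lagrange operator applied to $u/\rho$ equals $\rho^{-1}\dv DF(\nabla u)$.

Part (2) is now Lemma \ref{approx2}. For part (1), choose a ball in $\Omega$ in which $u$ is not a solution. Apply Lemma \ref{obst} to $u/\rho$ in this ball, and then Lemma \ref{approx1}.
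\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If (c) fails, then (a) fails, by Theorem \ref{thm2}(2) with any $\xi_0\ne0$.

Conversely, let $u\in C^1(\Omega)$ solve \eqref{eq} in $\Omega\setminus E$ but not in $\Omega$. There is a point $x_0$ such that $u$ is not a solution in any neighborhood of $x_0$. For the $p$-Laplacian we can choose $x_0$ with $\nabla u(x_0)\ne0$, because a $C^1$ function that is $p$-harmonic in $\{\nabla u\ne0\}$ is $p$-harmonic everywhere \cite{JLM01,JL05}. So in all cases $F$ is elliptic at $\xi_0=\nabla u(x_0)$. Theorem \ref{thm2}(1), applied in a small ball around $x_0$, shows that (c) fails.

Thus (a) and (c) are equivalent. The case $F=\frac12|\xi|^2$ gives the equivalence with (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By \cite{DT24}, $\kappa(E)>0$ if and only if $E$ supports a Jones--Wolff measure. Apply Theorem \ref{thm2}, with $\xi_0=0$ in the case of minimal graphs.
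\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
If $\sum_k\theta_k^2<\infty$, the natural probability measure $\mu$ on the Cantor set has zero density. Since $\beta_\mu^2\le\theta_\mu$, it satisfies $[\mu]^2\lesssim1+\sum_k\theta_k^2$. If $\sum_k\theta_k^2=\infty$, then $\kappa(E)=0$ by Mateu and Tolsa \cite{MT04}, so the set supports no Jones--Wolff measure. In both cases we conclude by Theorem \ref{thm1}.
\end{proof}

\begin{thebibliography}{MMPT21}

\bibitem[DO82]{DO82} A. M. Davie and B. {\O}ksendal, \emph{Analytic capacity and differentiability properties of finely harmonic functions}, Acta Math. 149 (1982).

\bibitem[DS93]{DS93} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem[DT24]{DT24} D. D\k{a}browski and X. Tolsa, \emph{The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem}, arXiv:2402.08615.

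\bibitem[DZ21]{DZ21} H. Dong and H. Zhu, \emph{Gradient estimates for singular $p$-Laplace type equations with measure data}, arXiv:2102.08584.

\bibitem[Gi19]{Gi19} D. Girela-Sarri\'on, \emph{Geometric conditions for the $L^2$-boundedness of singular integral operators with odd kernels with respect to measures with polynomial growth in $\R^d$}, J. Anal. Math. 137 (2019); arXiv:1505.07264.

\bibitem[GT01]{GT01} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[HKM93]{HKM93} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford Univ. Press, 1993.

\bibitem[JL05]{JL05} P. Juutinen and P. Lindqvist, \emph{Removability of a level set for solutions of quasilinear equations}, Comm. Partial Differential Equations 30 (2005).

\bibitem[JLM01]{JLM01} P. Juutinen, P. Lindqvist and J. J. Manfredi, \emph{On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation}, SIAM J. Math. Anal. 33 (2001).

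\bibitem[JNT18]{JNT18} B. Jaye, F. Nazarov and X. Tolsa, \emph{The measures with an associated square function operator bounded in $L^2$}, Adv. Math. 339 (2018).

\bibitem[KM13]{KM13} T. Kuusi and G. Mingione, \emph{Linear potentials in nonlinear potential theory}, Arch. Ration. Mech. Anal. 207 (2013).

\bibitem[KZ02]{KZ02} T. Kilpel\"ainen and X. Zhong, \emph{Removable sets for continuous solutions of quasilinear elliptic equations}, Proc. Amer. Math. Soc. 130 (2002).

\bibitem[LSW63]{LSW63} W. Littman, G. Stampacchia and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem[MMPT21]{MMPT21} A. Molero, M. Mourgoglou, C. Puliatti and X. Tolsa, \emph{$L^2$-boundedness of gradients of single layer potentials for elliptic operators with coefficients of Dini mean oscillation-type}, arXiv preprint, December 2021.

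\bibitem[MT04]{MT04} J. Mateu and X. Tolsa, \emph{Riesz transforms and harmonic $\mathrm{Lip}_1$-capacity in Cantor sets}, Proc. London Math. Soc. 89 (2004).

\bibitem[NTV03]{NTV03} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

\bibitem[Pa90]{Pa90} P. V. Paramonov, \emph{On harmonic approximation in the $C^1$-norm}, Mat. Sb. 181 (1990).

\bibitem[Pok05a]{Pok05a} A. V. Pokrovskii, \emph{Removable singularities of solutions of the minimal surface equation}, Funktsional. Anal. i Prilozhen. 39 (2005), no. 4, 62--68.

\bibitem[Pok05b]{Pok05b} A. V. Pokrovskii, \emph{Removable singularities of $p$-harmonic functions}, Differ. Equ. 41 (2005), 941--952.

\bibitem[Pon13]{Pon13} A. C. Ponce, \emph{Singularities of the divergence of continuous vector fields and uniform Hausdorff estimates}, Indiana Univ. Math. J. 62 (2013).

\bibitem[RT10]{RT10} A. Ruiz de Villa and X. Tolsa, \emph{Characterization and semiadditivity of the $C^1$-harmonic capacity}, Trans. Amer. Math. Soc. 362 (2010).

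\bibitem[To09]{To09} X. Tolsa, \emph{Uniform rectifiability, Calder\'on--Zygmund operators with odd kernel, and quasiorthogonality}, Proc. London Math. Soc. 98 (2009).

\bibitem[To26]{To26} X. Tolsa, \emph{Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457.

\bibitem[Vo03]{Vo03} A. Volberg, \emph{Calder\'on--Zygmund capacities and operators on nonhomogeneous spaces}, CBMS Regional Conf. Ser. in Math. 100, Amer. Math. Soc., 2003.

\end{thebibliography}

\end{document}
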